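\documentclass[a4paper, 11pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb}

\parskip=\smallskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\g}{\mathfrak{g}}

\begin{document}

\title[Homotopy types of elliptic manifolds]{Not every finite polyhedron has the homotopy type of an elliptic manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the fundamental group of an elliptic manifold has locally subexponential growth modulo a discrete subgroup of a connected Lie group. Consequently the mapping torus of the double covering of the circle is not homotopy equivalent to any elliptic manifold, although it is homotopy equivalent to an Oka manifold. The main step is a Hartogs type continuation of the spray over a Stein Riemann domain.
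\end{abstract}

\maketitle

\section{Introduction}

By Gromov's Oka principle \cite{Gromov-elliptic}, every homotopy class of maps from a Stein manifold to an elliptic manifold contains a holomorphic map. How much of homotopy theory becomes holomorphic in this way depends on the supply of targets, and Gromov asked whether every finite polyhedron has the homotopy type of an elliptic manifold. The question is also posed for the larger class of Oka manifolds, see \cite{Kusakabe-groups} and the introduction of \cite{Forstneric-ICM}, where already the possible fundamental groups are listed as unknown. We will answer it for elliptic manifolds. Our terminology is that of \cite{Forstneric-book}.

\begin{definition}
A \emph{spray} on a complex manifold $X$ consists of a holomorphic vector bundle $E\to X$ and a holomorphic map $s:E\to X$ whose restriction $s_x$ to each fibre $E_x$ sends $0$ to $x$. It is \emph{dominating} if every $s_x$ is a submersion at $0$. A manifold which carries a dominating spray is \emph{elliptic}.
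\end{definition}

\begin{definition}
A complex manifold $X$ is \emph{Oka} if every holomorphic map to $X$ from a neighborhood of a compact convex set $K\subset\C^k$, for any $k$, is a uniform limit on $K$ of entire maps $\C^k\to X$.
\end{definition}

\begin{definition}
A finitely generated group has \emph{subexponential growth} if the number of its elements of word length at most $k$ is $e^{o(k)}$. A group has \emph{locally subexponential growth} if all its finitely generated subgroups have subexponential growth.
\end{definition}

One has the inclusions
\[
\mathrm{homogeneous}\subseteq\mathrm{elliptic}\subseteq\mathrm{Oka}.
\]
The second one is an equality among Stein manifolds \cite{Gromov-elliptic}, among projective manifolds \cite{FL}, and more generally among weakly pseudoconvex manifolds with a positive line bundle \cite{KM}. Kusakabe \cite{Kusakabe-countable} showed that it is strict in general. For instance, the complement of a closed ball in $\C^n$, $n\geq3$, is not elliptic by Andrist and Wold \cite{AW} (see also \cite{ASW}), and it is Oka by \cite{Kusakabe-complements}. Compact examples are due to Kusakabe and Matsumura \cite{KM}. The obstructions in these papers depend on the complex structure: the complement of the ball is diffeomorphic to the homogeneous manifold $\C^n\setminus\{0\}$.

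Restrictions on the topology are known under additional hypotheses. Smooth algebraically elliptic varieties have finite fundamental groups \cite{Kusakabe-groups}, and projective Oka manifolds are special \cite{CW}, which constrains the linear representations of their fundamental groups. On the other hand, every discrete subgroup $N$ of a simply connected complex Lie group $G$ is the fundamental group of the elliptic manifold $G/N$. Thus free groups, surface groups and $\mathrm{SL}_k(\Z)$ all occur. We show that Lie groups are the only source of exponential growth. No compactness, convexity or K\"ahler assumption is made.

\begin{theorem}\label{main}
Let $X$ be a connected elliptic manifold and $\Gamma=\pi_1(X)$. Then $\Gamma$ has a normal subgroup $N$ such that
\begin{enumerate}
\item $N$ is a discrete subgroup of a connected complex Lie group $G$, and the action of $\Gamma$ on $N$ by conjugation extends to an action by automorphisms of $G$;
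\item $\Gamma/N$ has locally subexponential growth.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{groups}
A finitely generated solvable group is the fundamental group of an elliptic manifold if and only if it is polycyclic. Moreover, the fundamental group of any connected elliptic manifold has a finite dimensional linear representation with amenable kernel.
\end{corollary}

\begin{corollary}\label{polyhedron}
The mapping torus of the map $t\mapsto t^2$ of the unit circle is not homotopy equivalent to any elliptic manifold. It is homotopy equivalent to an Oka manifold of dimension four.
\end{corollary}

So the answer to Gromov's question is negative for elliptic manifolds, and the difference between elliptic and Oka manifolds is visible in homotopy theory. We use a single dominating spray throughout, and we do not decide the corresponding questions for subelliptic or Oka manifolds.

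The proof rests on the idea of Andrist and Wold \cite{AW}. The Taylor coefficients of a spray along the zero section are holomorphic functions, so the Hartogs phenomenon continues the spray, and the continued spray forces the manifold to contain the points which it reaches. Recently Kusakabe \cite{Kusakabe-domains} proved that every elliptic domain in a complex manifold is meromorphically pseudoconvex. In our situation there is no ambient manifold. We continue the spray over the space of values of the meromorphic functions of $X$, and a normalization of frames takes the place of the extension theorem for vector bundles used in \cite{AW}.

Along the level sets of the meromorphic functions the spray turns out to have many symmetries. That part adapts to sprays the methods of Nomizu \cite{Nomizu}, Gromov \cite{Gromov-rigid} and Dumitrescu \cite{Dumitrescu} for geometric structures. Obstructions to sprays in algebraic dimension zero were found in \cite{KM}.

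\section{Proof of Theorem \ref{main}}

Let $n=\dim X$, and let $s:E\to X$ be a dominating spray, with $E$ of rank $m$. Let $Y\to X$ be the universal covering, with deck group $\Gamma$. The spray lifts to a $\Gamma$-equivariant dominating spray on $Y$, which we also denote by $(E,s)$.

Choose meromorphic functions $z=(z_1,\dots,z_r)$ on $X$ with $\dd z_1\wedge\dots\wedge\dd z_r\not\equiv0$ and with $r\geq0$ as large as possible. Then
\begin{equation}\label{maximal}
\dd f\wedge \dd z_1\wedge\dots\wedge\dd z_r=0\quad\text{for every meromorphic function $f$ on $X$.}
\end{equation}
We regard $z$ also as a map on $Y$. Suppose that $\Sigma\subset X$ is a proper closed analytic subset outside of which $z$ is a holomorphic submersion. We then write $X^\circ=X\setminus\Sigma$, we let $Y^\circ\subset Y$ be the preimage of $X^\circ$, and we call the connected components of the fibres of $z:Y^\circ\to\C^r$ the \emph{leaves}.

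Riemann domains are Hausdorff and unramified. A connected complex manifold is called \emph{Liouville} if every plurisubharmonic function on it which is bounded above is constant. The manifold $Y$ is Liouville: such a function is constant on each set $s_y(E_y)$, hence locally constant. We will prove the following three statements in the next sections.

\begin{proposition}\label{stein}
For a suitable $\Sigma$ there exist a subgroup $\Gamma'\subset\Gamma$ of finite index, a connected Riemann domain $Q$ over $\C^r$ which is Stein and Liouville, and an action of $\Gamma'$ on $Q$ by automorphisms over $\C^r$ whose kernel maps every leaf to itself.
\end{proposition}

\begin{proposition}\label{symmetry}
There is a connected complex Lie group $G$, acting holomorphically and effectively on $Y$ and normalized by $\Gamma$, with the following property. For every choice of $\Sigma$ there is a leaf $\ell$ whose stabilizer $\Gamma_\ell\subset\Gamma$ contains $\Gamma_\ell\cap G$ with finite index. The elements of $\Gamma$ act on $G$ by Lie group automorphisms.
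\end{proposition}

\begin{proposition}\label{growth}
If a connected Riemann domain over $\C^r$ is Stein and Liouville, then its group of automorphisms over $\C^r$ has locally subexponential growth.
\end{proposition}

Put $N=\Gamma\cap G$. This is a normal subgroup of $\Gamma$. It is discrete in $G$, because the orbit maps of $G$ are continuous and $\Gamma$ acts freely and properly discontinuously. Let $K\subset\Gamma'$ be the kernel of the action on $Q$. By Proposition \ref{growth} the group $\Gamma'/K$ has locally subexponential growth, and hence so has its quotient $\Gamma'N/KN$. Since $K\subset\Gamma_\ell$, the group $KN/N$ is finite. Locally subexponential growth is inherited by extensions with finite kernel and by overgroups of finite index. Therefore it passes to $\Gamma'N/N$ and then to $\Gamma/N$.
$\hfill\square$

\medskip

Condition \eqref{maximal} will be used through the following result.

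\begin{theorem}[Rosenlicht \cite{Rosenlicht}]\label{rosenlicht}
Let a complex linear algebraic group act on an irreducible variety $W$. There are a dense invariant Zariski open set $W_0\subset W$ and finitely many invariant regular functions on $W_0$ whose common level sets are the orbits in $W_0$.
\end{theorem}

\begin{corollary}\label{tangent}
Let $D$ be a connected complex linear algebraic group, $P\to X$ a holomorphic principal $D$-bundle, and $V$ an affine space with an algebraic action of $D$. Let $\kappa$ be an equivariant map from $P$ to $V$ whose components are meromorphic functions. Then for all $p$ over a dense open subset of $X$, and all $u\in \mathrm T_pP$ which project into $\ker\dd z$, the vector $\dd\kappa(u)$ is tangent to the orbit of $\kappa(p)$.
\end{corollary}

\begin{proof}
The Zariski closure $W$ of the image of $\kappa$ is invariant, and it is irreducible since $P$ is connected. Let $h_i$ be the functions on $W_0$ given by Theorem \ref{rosenlicht}. By generic smoothness we may shrink $W_0$ so that it is smooth and $\bigcap_i\ker\dd h_i$ is everywhere the tangent space of the orbit. The functions $h_i\circ\kappa$ are meromorphic on $P$ and invariant, so they come from $X$. By \eqref{maximal} their differentials annihilate $u$ wherever $z$ is a holomorphic submersion and $\kappa$ is holomorphic with value in $W_0$.
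\end{proof}

\section{Proof of Proposition \ref{stein}}

If $r=0$ we take $\Sigma=\emptyset$, $\Gamma'=\Gamma$, and a point for $Q$. Assume that $r\geq1$.

Let $\mathcal G$ be the set of all germs, at points $(t_0,0)\in\C^r\times\C^r$, of holomorphic maps $\Phi(t,w)$ to $\C^r$ such that
\[
\Phi(t,0)=t,\qquad \det\partial_w\Phi(t,0)\neq0 .
\]
These are germs of local dominating sprays on $\C^r$. We give $\mathcal G$ the sheaf topology and the projection to $\C^r$ which sends a germ to $t_0$. By the identity theorem $\mathcal G$ is Hausdorff, so its components are Riemann domains. By Lemma \ref{hartogs} below they are Stein. The domain $Q$ will be a covering of one of them.

\medskip
\noindent\emph{Step 1. Normalization of frames.}
Let $P\to X$ be the bundle of frames $p:\C^m\to E_x$, and put $\sigma_p=s_x\circ p:\C^m\to X$. Let $\kappa_l(p)$ be the $l$-jet of $z\circ\sigma_p$ at $0$. The map $\kappa_l$ takes values in a linear representation $V_l$ of $\GL_m$ and satisfies $\kappa_l(pg)=\kappa_l(p)g$. Its components are meromorphic on $P$, and holomorphic over the set where $z$ is holomorphic. Let $d$ be the largest dimension of an orbit $\kappa_l(p)\GL_m$, for any $l$ and any $p$ over this set. Fix $k\geq1$ such that $d$ is attained by $\kappa_k$, and let $W\subset V_k$ be the Zariski closure of the image of $\kappa_k$. It is irreducible and invariant, and all its orbits have dimension at most $d$.

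Let $W_1$ be the set of smooth points of $W$ whose orbit has dimension $d$ and whose linear term is invertible on $\C^r=\C^r\times\{0\}\subset\C^m$. It is Zariski open in $W$, and it is nonempty since $s$ is dominating. Choose an affine subspace $\Pi\subset V_k$ through a point of $W_1$ which is complementary to the tangent space of the orbit there. Let $C$ be the set of points of $\Pi\cap W_1$ at which $\Pi$ is complementary to the tangent space of the orbit. Then $C$ is smooth, and
\[
a:C\times\GL_m\to W,\qquad a(c,g)=cg^{-1},
\]
is a submersion into the smooth part of $W$.

A morphism of complex algebraic varieties is a topological fibre bundle over a dense Zariski open subset of its target \cite[Corollaire 5.1]{Verdier}. Let $W^\circ$ be such a subset for $a$. Since $a$ is equivariant and dominant, we may take $W^\circ$ invariant, and the fibres over it are nonempty. Being algebraic, they have finitely many components. Put
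\[
X^\circ=\{x: z\text{ is holomorphic at }x\text{ and }\kappa_k(P_x)\subset W^\circ\},
\qquad P'=\{p\in P|_{X^\circ}:\kappa_k(p)\in C\}.
\]
Since $\kappa_k$ is meromorphic, $\Sigma=X\setminus X^\circ$ is a proper closed analytic subset of $X$. The linear terms of the points of $W^\circ$ have rank $r$, so $z$ is a submersion on $X^\circ$. If $p_0$ is a local section of $P$, then the projection $b:P'\to X^\circ$ is locally the pullback of $a$ by $\kappa_k\circ p_0$. Hence $P'$ is a complex manifold, and $b$ is a surjective holomorphic submersion and a topological fibre bundle whose fibres have finitely many components.

\medskip
\noindent\emph{Step 2. The spray descends to $\C^r$.}
We claim that for every $l\geq k$
\begin{equation}\label{descend}
\dd\kappa_l(u)=0\quad\text{if } u\in\mathrm T_pP'\text{ and }\dd(z\circ b)(u)=0 .
\end{equation}
As $z\circ b$ is a submersion, it suffices to prove this over a dense open subset of $X^\circ$. There Corollary \ref{tangent} gives $\beta\in\mathfrak{gl}_m$ with $\dd\kappa_l(u)=\kappa_l(p)\beta$. Truncating, we find that $\kappa_k(p)\beta=\dd\kappa_k(u)$ is tangent both to the orbit and to $\Pi$, so it vanishes. The isotropy algebra of $\kappa_l(p)$ is contained in that of $\kappa_k(p)$, and the two are equal by the maximality of $d$. Thus $\kappa_l(p)\beta=0$, which proves \eqref{descend}.

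From now on we restrict $\sigma_p$ to $\C^r$. By \eqref{descend}, near each point of $P'\times\{0\}$ we can write
\begin{equation}\label{Phi}
z(\sigma_p(w))=\Phi\big(z(b(p)),w\big)
\end{equation}
with a unique germ $\Phi\in\mathcal G$. This defines a continuous lift $\theta:P'\to\mathcal G$ of $z\circ b$. It is constant on the components of the fibres of $b$. Over a ball in $X^\circ$ on which $b$ is trivial, the set $(b,\theta)(P')\subset X^\circ\times\mathcal G$ is therefore a finite union of graphs of lifts of $z$. Any two of these are equal or disjoint, so the set is a finite covering of $X^\circ$. Let $X'$ be one of its components, and let $R$ be the component of $\mathcal G$ with $X'\subset X^\circ\times R$. We replace $P'$ by the preimage of $X'$ and put
\[
Y'=X'\times_XY\subset Y^\circ\times R,\qquad \widetilde P=P'\times_XY .
\]
Then $Y'\to Y^\circ$ is a finite covering, and $\widetilde P\to Y'$ is a fibre bundle whose fibres are nonempty and have finitely many components. The projection $\rho:Y'\to R$ and the map $\theta:\widetilde P\to R$ are $\Gamma$-invariant holomorphic submersions. For $p\in\widetilde P$ the map $\sigma_p$ takes values in $Y$. We write $y_1\sim y_2$ if $y_1,y_2\in Y'$ lie in the same component of a fibre of $\rho$.

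\medskip
\noindent\emph{Step 3. Sections of uniform size.}
By a \emph{ball} in $R$ we mean an open set which projects biholomorphically onto a ball in $\C^r$, with which we identify it. Its points are the germs of one map $\Phi$. We call the ball $B$ \emph{small} if there is a holomorphic map $w:B\times B\to\C^r$ with
\[
w(t,t)=0,\qquad\Phi(t,w(t,t'))=t' .
\]
By the inverse function theorem every point of $R$ lies in a small ball, whether or not it belongs to $\rho(Y')$. Balls contained in small balls are small.

A \emph{section} over $B$ is a holomorphic map $S:B\to Y$ such that $B_S=S^{-1}(Y^\circ)$ is nonempty and $\widehat S(t)=(S(t),t)$ lies in $Y'$ for all $t\in B_S$. The set $B_S$ is the complement of a proper analytic subset of $B$, so it is connected and dense.

Let $B$ be small, and let $p\in\widetilde P$ with $\theta(p)=t\in B$. Since $\sigma_p$ is entire, the map
\[
S_p(t')=\sigma_p(w(t,t'))
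\]
is defined on all of $B$. We check that it is a section. We have $S_p(t)\in Y^\circ$, and \eqref{Phi} gives $z(S_p(t'))=t'$ for $t'$ near $t$, hence on $B_{S_p}$. Take a path in $B_{S_p}$ from $t$ to $t'$, and lift its image under $S_p$ to the covering $Y'$, starting at the point below $p$. The $R$-component of the lift starts at $t$ and has the same projection to $\C^r$ as the given path, so it is the given path. Hence $(S_p(t'),t')\in Y'$. Thus through every point of $\rho^{-1}(B)$ there passes a section over the whole of $B$.

\medskip
\noindent\emph{Step 4. An identity principle.}
Let $S_1,S_2$ be sections over a small ball $B$. We claim that the relation $\widehat S_1(t)\sim\widehat S_2(t)$ holds either for all $t$ in the connected set $B_{S_1}\cap B_{S_2}$, or for none. It holds on an open set, since a path in a fibre of a submersion can be moved to the nearby fibres. Suppose that it holds at points $t_j$ which converge to $t^*\in B_{S_1}\cap B_{S_2}$.

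For $i=1,2$ there is a compact set $L_i\subset\widetilde P$ which meets every component of every fibre of $\widetilde P\to Y'$ over a neighborhood of $\widehat S_i(t^*)$. Let $j$ be large, and choose $p_{1j}\in L_1$ over $\widehat S_1(t_j)$. Join $\widehat S_1(t_j)$ to $\widehat S_2(t_j)$ in $\rho^{-1}(t_j)$, and lift this path to $\widetilde P$ starting at $p_{1j}$. Continue the lift, within the fibre over $\widehat S_2(t_j)$, to a point $p_{2j}\in L_2$. Then $p_{1j}$ and $p_{2j}$ lie in one component $\Lambda_j$ of the complex manifold $\theta^{-1}(t_j)$.

Since $w(t_j,t^*)\to0$ and $L_i$ is compact, we have $S_{p_{ij}}(t^*)\to S_i(t^*)$. For large $j$ the point $\widehat S_{p_{ij}}(t^*)$ therefore lies in $\rho^{-1}(t^*)$ and is close to $\widehat S_i(t^*)$, so that
\[
\widehat S_{p_{ij}}(t^*)\sim\widehat S_i(t^*),\qquad i=1,2 .
\]
The map $p\mapsto S_p(t^*)$ is holomorphic on $\Lambda_j$. The set of $p\in\Lambda_j$ which it sends to $Y^\circ$ contains $p_{1j}$ and $p_{2j}$ and has analytic complement, so it is connected. By Step 3 the map $p\mapsto\widehat S_p(t^*)$ sends this set continuously into $\rho^{-1}(t^*)$. Hence $\widehat S_1(t^*)\sim\widehat S_2(t^*)$, and the claim follows.

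\medskip
\noindent\emph{Step 5. The domain $Q$.}
Call two sections over a small ball $B$ equivalent if the first alternative of Step 4 holds, and let $\mathcal S(B)$ be the set of classes. For a ball $B'\subset B$ the restriction $\mathcal S(B)\to\mathcal S(B')$ is injective by Step 4 and surjective by Step 3. So these sets define a covering $\mathcal Q\to R$ whose sheets over $B$ are the elements of $\mathcal S(B)$, and $\Gamma$ acts on $\mathcal Q$ over $R$. For $y\in Y'$ let $\tau(y)$ be the point over $\rho(y)$ given by a section $S$ through $y$. All $y'$ near $y$ satisfy $y'\sim\widehat S(\rho(y'))$. Hence $\tau:Y'\to\mathcal Q$ is a continuous lift of $\rho$, and thus a holomorphic submersion. It is equivariant, and
\begin{equation}\label{separate}
\tau(y_1)=\tau(y_2)\iff y_1\sim y_2 .
\end{equation}

Since $Y^\circ$ is connected, $Y'$ has finitely many components, and each of them covers $Y^\circ$. Let $Y'_0$ be one of them, let $\Gamma'$ be its stabilizer, and let $Q$ be the component of $\mathcal Q$ containing $\tau(Y'_0)$. Then $\Gamma'$ has finite index and acts on $Q$. By \eqref{separate} the kernel of this action preserves every leaf. As a covering of the Stein manifold $R$, the domain $Q$ is Stein \cite{Stein}.

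It remains to see that $Q$ is Liouville. If the sheet defined by a section $S$ meets the open set $\tau(Y_0')$, then $\widehat S(B_S)\subset Y_0'$ by \eqref{separate}, so the sheet lies in $\tau(Y'_0)$ up to a proper analytic subset. As $Q$ is connected, $\tau(Y_0')$ has full measure in $Q$. Let $u$ be plurisubharmonic and bounded above on $Q$. The maximum of $u\circ\tau$ over the fibres of $Y'_0\to Y^\circ$ is plurisubharmonic and bounded above on $Y^\circ$. It extends to $Y$, and so it is constant. Thus $u\circ\tau$ attains its maximum and is constant on $Y'_0$. Then $u$ is constant almost everywhere, and hence constant.
$\hfill\square$

\medskip

We have used the following Hartogs theorem for local sprays, whose proof is the power series argument of \cite{AW}. Let $\triangle^r$ be the unit polydisc. For $r\geq2$, a \emph{Hartogs figure} is a set
\[
H=\{\xi\in\triangle^r:|\xi_1|>1-\epsilon\ \text{ or }\ \max_{i\geq2}|\xi_i|<\epsilon\},\qquad 0<\epsilon<1 .
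\]

\begin{theorem}[Oka; Docquier and Grauert \cite{DG}]\label{oka}
A connected Riemann domain $R$ over $\C^r$, $r\geq2$, is Stein if every locally biholomorphic map from a Hartogs figure to $R$ extends to a holomorphic map $\triangle^r\to R$.
\end{theorem}

\begin{lemma}\label{hartogs}
Every component $R$ of $\mathcal G$ is Stein.
\end{lemma}

\begin{proof}
For $r=1$ it is an open Riemann surface. Let $r\geq2$, and let $h:H\to R$ be locally biholomorphic. The coefficients in $\Phi(t,w)=\sum_\alpha c_\alpha(t)w^\alpha$ are holomorphic maps $c_\alpha:R\to\C^r$. On each compact subset of $R$ they satisfy Cauchy estimates $|c_\alpha|\leq M^{|\alpha|+1}$. By the Hartogs theorem $c_\alpha\circ h$ extends to a holomorphic map $g_\alpha$ on $\triangle^r$. The distinguished boundaries of the concentric polydiscs of radius close to $1$ lie in $H$, so the $g_\alpha$ satisfy estimates of the same form on compact subsets of $\triangle^r$. Therefore $\sum_\alpha g_\alpha(\xi)w^\alpha$ converges near $\triangle^r\times\{0\}$.

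The Jacobian of $g_0$ and the determinant of $(g_\alpha)_{|\alpha|=1}$ have no zeros on $H$. Their reciprocals extend as well, so they have no zeros on $\triangle^r$. Given $\xi\in\triangle^r$, we use the inverse of $g_0$ near $\xi$ to form the germ of $\sum_\alpha g_\alpha(g_0^{-1}(t))w^\alpha$ at $(g_0(\xi),0)$. It belongs to $\mathcal G$, and this defines a holomorphic extension $\triangle^r\to R$ of $h$. Now apply Theorem \ref{oka}.
\end{proof}

\section{Proof of Proposition \ref{symmetry}}

In a chart of $Y$ and a trivialization of $E$ we write the spray as $s(x,v)$. A holomorphic vector field $\zeta$ is \emph{liftable} at $x_0$ if there is a holomorphic $m\times m$ matrix $B(x)$ near $x_0$ such that
\begin{equation}\label{killing}
\zeta(s(x,v))=\partial_xs(x,v)\,\zeta(x)+\partial_vs(x,v)\,B(x)v
\end{equation}
near $(x_0,0)$. This says that the fibrewise linear vector field $\widehat\zeta=(\zeta,Bv)$ on $E$ satisfies $\dd s(\widehat\zeta)=\zeta\circ s$, so it does not depend on the coordinates. The fields which are liftable at $x_0$ form a complex Lie algebra.

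\medskip
\noindent\emph{Step 1. Killing fields.}
Let $\zeta$ be defined on a connected chart. Expanding \eqref{killing} in powers of $v$ gives countably many linear equations $\lambda_\nu(x)B=\mu_\nu(x)$ with holomorphic coefficients. Finitely many of the rows $(\lambda_\nu,\mu_\nu)$ span all of them over the field of meromorphic functions on the chart. So the germs $(B,f)$ with $\lambda_\nu B=f\mu_\nu$ for all $\nu$ are the solutions of a finite system, and they form a coherent sheaf. The components $f$ form a coherent ideal, whose zero set is the set $Z(\zeta)$ of points where $\zeta$ is not liftable. Hence $Z(\zeta)$ is a closed analytic set. We call a field $\zeta$ on a connected open set a \emph{Killing field} if $Z(\zeta)$ is a proper subset. This property is preserved by restriction and by analytic continuation.

Suppose that $(\zeta,B)$ is a formal power series solution of \eqref{killing} at $(x_0,0)$. Setting $x=x_0$ shows that $\zeta(s(x_0,v))$ converges. Since $s(x_0,\cdot)$ has a holomorphic right inverse near $x_0$, the series $\zeta$ converges. The finite linear system for $B$ has a formal solution, and therefore a convergent one, because the ring of formal power series is faithfully flat over the ring of convergent ones. Thus $\zeta$ is the germ of a Killing field.

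By domination, every point of $Y$ has a connected neighborhood $U$ with a holomorphic map $v:U\times U\to\C^m$ such that
\begin{equation}\label{reach}
v(x,x)=0,\qquad s(x,v(x,x'))=x' .
\end{equation}
Let $\zeta$ be a Killing field on a connected open subset of $U$, and fix a point $x$ where it is liftable. Substituting $v=v(x,x')$ in \eqref{killing} expresses $\zeta(x')$ by a formula which is holomorphic for all $x'\in U$. Hence $\zeta$ extends to $U$. So Killing fields continue along all paths, and as $Y$ is simply connected they extend to $Y$.

Let $\g$ be the Lie algebra of Killing fields on $Y$. It is invariant under $\Gamma$. Any finitely many of its elements are liftable at a common point $x$, and by the same formula $\zeta$ is determined by $(\zeta(x),B(x))$. Hence $\dim\g\leq n+m^2$. Let $Z$ be the set of points $y$ at which some element of $\g$ is not liftable, or at which $\g(y)\subset\mathrm T_yY$ does not have maximal dimension. This is a proper closed analytic subset of $Y$, invariant under $\Gamma$.

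\medskip
\noindent\emph{Step 2. Completeness.}
Let $\zeta\in\g$, with real flow $\varphi_t$. If $\widehat\zeta$ is a lift over a connected open set, then by the identity theorem $\dd s(\widehat\zeta)=\zeta\circ s$ holds on the entire fibres over that set. Choose $T>0$ such that the open set $\Omega$ of points whose trajectory exists for $t\in[0,T]$ is nonempty. Since $Z$ has real codimension at least two, almost every $x\in\Omega$ has a trajectory which avoids $Z$ during this time. For such $x$ the flows of finitely many local lifts give linear isomorphisms $A_t:E_x\to E_{\varphi_t(x)}$, $0\leq t\leq T$, and $t\mapsto s(A_tv)$ is a trajectory of $\zeta$ for every $v\in E_x$. Hence $s(E_x)\subset\Omega$. By \eqref{reach} it follows that $\Omega$ is closed, so $\Omega=Y$. The same applies to $-\zeta$, and so $\zeta$ is complete.

A finite dimensional Lie algebra of complete vector fields is the Lie algebra of a connected Lie transformation group \cite{Palais}. Let $G$ be this group for $\g$. It is a complex Lie group acting holomorphically and effectively. Since $\Gamma$ preserves $\g$, it normalizes $G$ and acts on it by Lie group automorphisms.

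\medskip
\noindent\emph{Step 3. The leaves are tangent to the orbits.}
Let $D_k$ be the group of $k$-jets of germs $(\varphi,A)$, where $\varphi$ is an automorphism of $(\C^n,0)$ and $A:(\C^n,0)\to\GL_m$. It is a connected linear algebraic group. It acts algebraically on the space of $k$-jets of maps $(\C^n\times\C^m,0)\to(\C^n,0)$ by
\[
s\mapsto\varphi^{-1}\big(s(\varphi(x),A(x)v)\big).
\]
The $k$-jets of centered charts of $X$, together with trivializations of $E$, form a principal $D_k$-bundle over $X$. The $k$-jet of the spray is an equivariant holomorphic map on this bundle. By Baire's theorem there is a dense set of points of $X^\circ$ over which the conclusion of Corollary \ref{tangent} holds for all $k$ at once.

Take coordinates centered at such a point, and let $u\in\ker\dd z$. Translating the chart by $tu$ replaces the spray by $s(x+tu,v)-tu$, whose derivative at $t=0$ is $\partial_xs\cdot u-u$. The $k$-jet of this derivative is tangent to the $D_k$-orbit. This means that \eqref{killing} can be solved modulo terms of degree greater than $k$, with $\zeta(0)=u$. The $k$-jets of these solutions form an inverse system of nonempty finite dimensional affine spaces, and such a system has a nonempty limit. So there is a formal solution, and by Step 1 a Killing field, with $\zeta(0)=u$. By continuity we conclude that
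\begin{equation}\label{orbits}
\ker\dd_yz\subset\g(y)\quad\text{for all }y\in Y^\circ\setminus Z .
\end{equation}

\medskip
\noindent\emph{Step 4. The stabilizer of a leaf.}
Fix $y\in Y^\circ\setminus Z$ and coordinates centered at $y$, and let $\ell$ be the leaf through $y$. Let $H_k\subset D_k$ be the stabilizer of the $k$-jet of $s$, and let $I_k\subset\GL_m$ be its image under $(\varphi,A)\mapsto A(0)$. The $I_k$ form a decreasing sequence of algebraic groups, so they are equal to one algebraic group $I$ for large $k$. Let $I^0$ be its identity component.

Let $\beta$ be in the Lie algebra of $I$. It comes from the Lie algebra of $H_k$ for every $k$. As in Step 3 we obtain a formal solution of \eqref{killing} with $\zeta(0)=0$ and $B(0)=\beta$. Then $\zeta\in\g$, and $\zeta(s_y(v))=\dd_vs_y(\beta v)$ for all $v\in E_y$. Integrating, we find that
\begin{equation}\label{isotropy}
\text{for every $A\in I^0$ there is $g\in G$ with }\ g\circ s_y=s_y\circ A .
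\end{equation}

Now let $\gamma\in\Gamma_\ell$. The points $y$ and $\gamma y$ lie in the connected manifold $\ell\setminus Z$. By \eqref{orbits} this manifold is tangent to the regular foliation which $\g$ defines on $Y\setminus Z$. So $y$ is joined to $\gamma y$ by finitely many pieces of trajectories of Killing fields in $Y\setminus Z$. Composing the flows and their local lifts gives $g\in G$ with $gy=\gamma y$, whose germ at $y$ lifts to a bundle isomorphism commuting with $s$. Hence $h=g^{-1}\gamma$ fixes $y$ and has a lift whose jets lie in the groups $H_k$. In particular $h\circ s_y=s_y\circ A$ for some $A\in I$.

Suppose that $\gamma_1,\gamma_2\in\Gamma_\ell$ lead in this way to $h_1,h_2$ and $A_1,A_2$ with $A_1\in I^0A_2$. By \eqref{isotropy} we have $h_1\circ s_y=g'\circ h_2\circ s_y$ for some $g'\in G$. The image of $s_y$ has interior points, so $h_1=g'h_2$, and thus $\gamma_1\gamma_2^{-1}\in G$. Therefore the index of $\Gamma_\ell\cap G$ in $\Gamma_\ell$ is at most $[I:I^0]$, which is finite.
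$\hfill\square$

\section{Proof of Proposition \ref{growth}}

Relations between the Liouville property of a covering and the size of its group go back to Lyons and Sullivan \cite{LS}, see also \cite{LZ}. The argument below combines an $L^2$ estimate with a count of jets in the manner of Siegel \cite{Siegel}.

Let $z:Q\to\C^r$ be the domain; we may assume $r\geq1$. Let $\Delta$ be a group of automorphisms over $\C^r$ with a finite symmetric generating set containing the identity, and let $\Delta_k$ be the set of elements of length at most $k$. Suppose that the growth is not subexponential. By submultiplicativity there is then $c>0$ with $|\Delta_k|\geq e^{ck}$ for all $k$.

After an affine change of $z$ there is a point $q\in Q$ with $z(q)=0$ and with a neighborhood $B_3$ which $z$ maps biholomorphically onto the ball of radius $3$. Let $B_1\subset B_2\subset B_3$ correspond to the closed balls of radii $1$ and $2$. The group $\Delta$ acts freely, and the translates of $B_3$ are pairwise disjoint.

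We use H\"ormander's theorem in the following form \cite{Demailly}. If $\psi$ is plurisubharmonic on a Stein Riemann domain and $\alpha$ is a $\overline\partial$-closed $(0,1)$-form, then $\overline\partial u=\alpha$ has a solution with
\[
\int|u|^2e^{-\psi-|z|^2}\leq C\int|\alpha|^2e^{-\psi-|z|^2},
\]
provided that the right hand side is finite. Here the metric and the measure are the Euclidean ones. Take $\psi=2r\log|z|$ and $\alpha=\overline\partial\chi$, where $\chi$ is a smooth function supported in $B_1$ and equal to $1$ near $q$. Then $u$ is holomorphic near $z^{-1}(0)$ and vanishes on this set. So $f=\chi-u$ is holomorphic, $f(q)=1$, and $f(\gamma q)=0$ for $\gamma\neq1$. The function $f$ is square integrable for the invariant weight $(1+|z|)^{-2r}e^{-|z|^2}$. By the mean value inequality it is bounded on $\Delta L$ for every compact set $L\subset Q$.

Let $T_k$ be the largest integer less than $e^{ck/r}$. There are at most $T_k^r<|\Delta_k|$ monomials of degree less than $T_k$. Hence some function
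\[
F_k=\sum_{\gamma\in\Delta_k}a_\gamma\, f\circ\gamma^{-1},\qquad\max_\gamma|a_\gamma|=1,
\]
vanishes to order at least $T_k$ at $q$. Put $u_k=\log|F_k|$. For compact $L$ we have
\begin{equation}\label{upper}
u_k\leq Ck+C_L\quad\text{on }\Delta L,
\end{equation}
with constants independent of $k$. Let $M_k(\gamma)=-\max_{\gamma B_1}u_k$ and $\epsilon=c/(3r)$. The Schwarz lemma on $B_2$ gives
\[
M_k(1)\geq T_k\log2-Ck-C_{B_2}\geq e^{2\epsilon k}
\]
for large $k$. On the other hand $F_k(\gamma q)=a_\gamma$, so $M_k(\gamma)\leq0$ for some $\gamma\in\Delta_k$.

Join $1=\gamma_0,\gamma_1,\dots,\gamma_k=\gamma$ so that each $\gamma_j^{-1}\gamma_{j+1}$ is a generator. There is a first index $j$ with $M_k(\gamma_{j+1})<e^{-\epsilon}M_k(\gamma_j)$, and for this index $M_k(\gamma_j)\geq e^{\epsilon k}$. Passing to a subsequence we may assume that $\delta=\gamma_j^{-1}\gamma_{j+1}$ does not depend on $k$. The plurisubharmonic functions $v_k=(u_k\circ\gamma_j)/M_k(\gamma_j)$ satisfy
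\[
\max_{B_1}v_k=-1,\qquad\max_{\delta B_1}v_k>-e^{-\epsilon},\qquad\limsup_{k\to\infty}\,\max_Lv_k\leq0
\]
for every compact $L$, the last by \eqref{upper}. By compactness of plurisubharmonic functions, a subsequence converges in $L^1_{\mathrm{loc}}$ to a plurisubharmonic function $v\leq0$. Since $Q$ is Liouville, $v$ is a constant, and $v\leq-1$. Hartogs' lemma (see \cite[Theorems 3.2.12 and 3.2.13]{Hormander} for both facts) now gives $\limsup_k\max_{\delta B_1}v_k\leq-1<-e^{-\epsilon}$, a contradiction.
$\hfill\square$

\section{Proof of Corollaries \ref{groups} and \ref{polyhedron}}

\begin{proof}[Proof of Corollary \ref{groups}]
Let $\Gamma$, $N$ and $G$ be as in Theorem \ref{main}, and suppose first that $\Gamma$ is finitely generated and solvable. Discrete solvable subgroups of connected Lie groups are finitely generated \cite{Mostow}. This applies to all subgroups of $N$, so $N$ is polycyclic. A finitely generated solvable group of subexponential growth is polycyclic \cite{Milnor}. Hence $\Gamma/N$ is polycyclic, and so is $\Gamma$. Conversely, a polycyclic group $\Gamma$ embeds in $\mathrm{SL}_k(\Z)$ for some $k$ \cite{Auslander}. It is then the fundamental group of $\mathrm{SL}_k(\C)/\Gamma$, which carries the dominating spray $(x,v)\mapsto\exp(v)x$.

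For the second statement let $K$ be the kernel of the representation of $\Gamma$ on the Lie algebra of $G$. Then $K$ acts trivially on $G$, so $K\cap N$ is abelian. The group $K/(K\cap N)$ has locally subexponential growth and is therefore amenable. Hence $K$ is amenable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{polyhedron}]
The mapping torus is a finite aspherical polyhedron whose fundamental group is the Baumslag--Solitar group
\[
\langle a,t\mid tat^{-1}=a^2\rangle=\Z[\tfrac12]\rtimes\Z .
\]
This group is solvable. It is not polycyclic, because $\Z[\frac12]$ is not finitely generated. So the first statement follows from Corollary \ref{groups}.

For the second one, consider the automorphism $(x,y)\mapsto\big(\frac38(3x-x^3)+\frac14y,\;x\big)$ of $\C^2$. It commutes with $-\mathrm{id}$, and it has the fixed points $\pm(1,1)$, both with eigenvalues $\pm\frac12$. Their basins of attraction are disjoint, they are interchanged by $-\mathrm{id}$, and each is biholomorphic to $\C^2$ \cite{RR}. Let $\psi$ map $\C^2$ biholomorphically onto one of them. Then
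\[
\phi(t,w)=(t^2,\,t\psi(w))
\]
is an injective holomorphic self-map of $\C^*\times\C^2$, and it induces multiplication by $2$ on the fundamental group.

Let $M$ be the direct limit of a sequence of copies of $\C^*\times\C^2$, each embedded in the next by $\phi$. Every compact subset of $M$ lies in one of the copies. Hence $M$ is an aspherical Oka manifold with $\pi_1(M)=\Z[\frac12]$. Applying $\phi$ in every copy defines an automorphism $\phi_M$ of $M$, which acts on $\pi_1(M)$ as multiplication by $2$. Let $X$ be the quotient of $M\times\C$ by the free and properly discontinuous action of $\Z$ generated by $(x,\xi)\mapsto(\phi_M(x),\xi+1)$. Maps from convex sets lift to the covering $M\times\C$, so $X$ is Oka. It is aspherical with fundamental group $\Z[\frac12]\rtimes\Z$, and hence it is homotopy equivalent to the mapping torus.
\end{proof}

\end{document}
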